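\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}
\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathrm{L}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\Sob}{\mathrm{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dd}{\,\mathrm{d}}

\title[Brezis' Maximal Regularity Problem for Differential Operators]
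{Brezis' Maximal Regularity Problem for Differential Operators:\\ Failure for Schr\"odinger Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a differential operator can generate an analytic semigroup on a reflexive Lebesgue space without having maximal regularity. For every $p\in(1,\infty)\setminus\{2\}$ and every domain $\Omega\subset\mathbb{R}^d$ with $d\ge2$, we construct a smooth real potential $V$ such that the self-adjoint operator $\Delta-V$ generates a positive, bounded analytic semigroup on $\mathrm{L}^p(\Omega)$ for which maximal regularity fails on every time interval. In particular, contractivity cannot be omitted from Weis' theorem on positive semigroups. The proof starts from explicit matrices that couple a growing number of lacunary scales. Their semigroups are bounded independently of this number, while a square function of their resolvents is not. We realise the matrices by tunnelling between small potential wells. The same matrices give a positive semigroup that is analytic on every $\mathrm{L}^p$, $1<p<\infty$, and has maximal regularity only for $p=2$, and a positive power-bounded operator on $\mathrm{L}^p$ for which the pointwise ergodic theorem fails.
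\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Brezis' maximal-regularity problem}

Let $-A$ generate a $\C_0$-semigroup on a Banach space $X$, and let $0<T<\infty$ and $1<r<\infty$. The operator $A$ has \emph{maximal regularity} if, for every $f\in\Leb^r(0,T;X)$, the mild solution of
\[
  \partial_tu+Au=f\quad\text{on }(0,T),\qquad u(0)=0,
\]
belongs to $W^{1,r}(0,T;X)$. In that case $Au\in\Leb^r(0,T;X)$ as well. The property does not depend on $r$ or $T$, is unaffected by adding a constant to $A$, and forces the semigroup to be analytic; see \cite{Dore} and \cite[Chapter~17]{HNVW}.

On Hilbert spaces analyticity is also sufficient, by de Simon's theorem \cite{deSimon}. Brezis asked whether the same is true on $\Leb^p$ for $1<p<\infty$. Kalton and Lancien \cite{KL} showed that it is not, unless $p=2$. Fackler \cite{Fackler14} made their construction explicit and proved that maximal regularity does not extrapolate from $\Leb^2$ to $\Leb^p$. These operators are multipliers with respect to conditional Schauder decompositions. Further examples, built from multiplication operators on mixed-norm sequence spaces, appear in the recent work \cite{LNVW}.

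\subsection*{Differential operators and positive semigroups}

For operators that come from partial differential equations, the general results point in the other direction. An analytic semigroup on $\Leb^2$ gives maximal regularity on $\Leb^p$ if it is contractive on all Lebesgue spaces \cite{Lamberton} or satisfies Gaussian bounds \cite{HP}. Generalised Gaussian bounds suffice in the corresponding open range of exponents, and this covers many singular Schr\"odinger operators \cite{BK}. Weis \cite{Weis2} proved maximal regularity for every analytic semigroup on a single space $\Leb^p$ that is positive and contractive for real times.

Two questions are left by these results.
\begin{enumerate}[label=(Q\arabic*)]
  \item Does Brezis' question have a positive answer for differential operators?
  \item Does it have a positive answer for positive semigroups on $\Leb^p$?
\end{enumerate}
We refer to \cite{Fackler15} for a survey of the counterexamples and open problems in this area. The closest result on (Q2) is due to Fackler \cite{Fackler16}, who found positive counterexamples on the lattices $\ell^p(\ell^q)$ with $p\ne q$, which are not Lebesgue spaces. To our knowledge, both questions have remained open.

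The non-autonomous counterpart of (Q1) is Lions' problem for divergence-form operators. There Niebel \cite{Niebel} recently replaced an abstract counterexample by a real scalar diffusion coefficient. We carry the principle of his construction over to the autonomous problem and answer (Q1) and (Q2) in the negative with one operator.

\begin{theorem}[A Schr\"odinger operator without maximal regularity]\label{thm:main}
  Let $d\ge2$, let $\Omega\subset\R^d$ be a nonempty open set, and let $p\in(1,\infty)\setminus\{2\}$. There is a real-valued $V\in\C^\infty(\Omega)$ such that $-\Delta+V\ge1$ on $\C_c^\infty(\Omega)$ and the Friedrichs extension $H$ has the following properties.
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item The operators $e^{-tH}$ extend to a positive, exponentially stable, bounded analytic $\C_0$-semigroup on $\Leb^p(\Omega)$. Its generator $-H_p$ satisfies $\C_c^\infty(\Omega)\subset D(H_p)$, and $H_pu=-\Delta u+Vu$ in distributions for every $u\in D(H_p)$.
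    \item The operator $H_p$ does not have maximal regularity. That is, for all $0<T<\infty$ and $1<r<\infty$ there is $f\in\Leb^r(0,T;\Leb^p(\Omega))$ such that the mild solution of
    \[
      \partial_tu-\Delta u+Vu=f,\qquad u(0)=0,
    \]
    satisfies $\partial_tu\notin\Leb^r(0,T;\Leb^p(\Omega))$.
  \end{enumerate}
\end{theorem}

One may take $\Omega=\R^d$, so no boundary condition is responsible for the failure. The potential depends on $p$. If we do not ask for a differential operator, then one positive semigroup serves for all exponents, and for a given exponent it can be almost contractive.

\begin{theorem}[Almost contractive positive semigroups]\label{thm:positive}
  Let $0<\eps\le1$. There is a positive semigroup on a countable measure space which, for every $1<p<\infty$, is a bounded analytic $\C_0$-semigroup of angle $\pi/2$ on $\Leb^p$ with
  \[
    \sup_{t\ge0}\norm{e^{-tA}}_{\Leb^p\to\Leb^p}\le1+C(p)\eps,
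  \]
  and $A$ has maximal regularity on $\Leb^p$ if and only if $p=2$.
\end{theorem}

Weis' theorem is closely related to Akcoglu's theorem \cite{Akcoglu}, according to which the ergodic averages of a positive contraction on $\Leb^p$ converge almost everywhere. Contractivity cannot be relaxed there either.

\begin{corollary}[Divergent ergodic averages]\label{cor:ergodic}
  Let $1<p<\infty$ and $\delta>0$. There are a positive operator $Q$ on $\Leb^p$ of a $\sigma$-finite measure space and $0\le f\in\Leb^p$ such that $\sup_n\norm{Q^n}\le1+\delta$ and
  \[
    \sup_{n\ge1}\frac1n\sum_{k=1}^nQ^kf=\infty
    \qquad\text{on a set of positive measure}.
  \]
\end{corollary}

A dominated ergodic theorem for all positive mean-bounded operators is asserted in \cite{Brunel}. In that generality it is incompatible with Corollary~\ref{cor:ergodic}, whose proof uses only the explicit matrix calculation of Section~\ref{sec:model}.

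\subsection*{Mechanism}

For a generator $-A$ on $\Leb^p$ and $0<T\le\infty$, put
\[
  \cN_T(A)=\sup_{0<t<T}\max\bigl\{\norm{e^{-tA}}_p,\norm{tAe^{-tA}}_p\bigr\}.
\]
Let $\cR_T(A)\in[0,\infty]$ be the best constant in
\begin{equation}\label{eq:square}
  \Bigl\|\Bigl(\sum_k\abs{(1+t_kA)^{-1}f_k}^2\Bigr)^{1/2}\Bigr\|_p
  \le\cR_T(A)\Bigl\|\Bigl(\sum_k\abs{f_k}^2\Bigr)^{1/2}\Bigr\|_p
\end{equation}
for finite families $t_k\in(0,T)$ and $f_k\in\Leb^p$. Here $T$ is always small enough for the resolvents to be given by the Laplace transform. Analyticity is equivalent to $\cN_1(A)<\infty$, whereas maximal regularity requires $\cR_T(A)<\infty$ for small $T$. We have to separate these two quantities.

The idea that we take from \cite{Niebel} is to place a growing number $M$ of lacunary modes in each of a sequence of disjoint blocks. In that paper the H\"older seminorm is tested on one time increment at a time, where the modes sum geometrically, while the $\Leb^2$-norm of the time derivative gains a factor $M^{1/2}$. Here $\cN_T$ plays the role of the H\"older seminorm, and the square function in \eqref{eq:square} counts the modes.

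Our modes are the indicator functions of $M$ generations of dyadic intervals. Each interval $I$ carries a reservoir which feeds the points $s\in I$. The points respond at lacunary times $2^s$, and the reservoir empties just after the last point of $I$ has responded. Near time $2^j$, therefore, only the intervals containing $j$ matter. Their lengths form a geometric sequence, and so $\cN_\infty\lesssim1$. In \eqref{eq:square}, however, each interval may be tested at its own time. Every point is then counted $M$ times, and
\[
  \cR_\infty\gtrsim M^{1/2-1/p}.
\]
The mismatch between $\ell^2$ and $\ell^p$ in this exponent also underlies \cite{KL,Fackler14}. The ordering of the time scales is what makes it compatible with positivity.

Let $p>2$. We represent each point and each reservoir by a small potential well whose ground state tunnels weakly into the surrounding space. Two wells interact through the Green function, and a nested arrangement of the centres reproduces the relation $s\in I$. The interaction is symmetric and very small in $\Leb^2$. In $\Leb^p$, the transfer from a well of radius $r$ to one of radius $r'$ is multiplied by $(r/r')^{d/2-d/p}$. We choose the radii so that only the transfer from reservoirs to points survives.

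Realising a matrix as the low-energy part of a differential operator is a classical device, see Colin de Verdi\`ere \cite{CdV}, and capacitance matrices play a similar role for high-contrast resonators \cite{ADH}. What we need in addition is an $\Leb^p$-bound for all times that is independent of the size of the matrix. Rescaled copies of the resulting blocks, separated by high potential walls, give Theorem~\ref{thm:main}.

\subsection*{Notation}
We write $\norm{\cdot}_p$ for the norm of $\Leb^p$ and for the operator norm on it, $p'$ for the conjugate exponent, and $B$ for the open unit ball of $\R^d$. An operator is called positive if it preserves nonnegative functions. We set $F_0(\lambda)=e^{-\lambda}$ and $F_1(\lambda)=\lambda e^{-\lambda}$, and the index $i$ always ranges over $\{0,1\}$.

\section{Dyadic modes and the matrix model}\label{sec:model}

We detect the failure of maximal regularity through the following known result.

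\begin{proposition}[Necessity of the square-function estimate]\label{prop:criterion}
  Let $1<p<\infty$ and let $-A$ generate an analytic $\C_0$-semigroup on $\Leb^p$. If $A$ has maximal regularity, then $\cR_T(A)<\infty$ for all sufficiently small $T>0$.
\end{proposition}

Indeed, for large $\omega$ the operator $\omega+A$ has maximal regularity on the half-line \cite{Dore}. Hence $\{\lambda(\lambda+\omega+A)^{-1}:\lambda>0\}$ is $R$-bounded; see \cite{CP} and \cite[Theorem~4.2]{Weis1}. The same then holds for $\{\lambda(\lambda+A)^{-1}:\lambda\ge2\omega\}$, and on $\Leb^p$ this is equivalent to \eqref{eq:square} by Khintchine's inequality.

Fix an integer $M\ge1$ and $0<\eps\le1$. Put $N=2^{M-1}$ and $S=\{1,\dots,N\}$. Let $\cD$ be the family of dyadic intervals
\[
  \{k2^m+1,\dots,(k+1)2^m\}\subset S,\qquad 0\le m\le M-1.
\]
Each $s\in S$ lies in exactly $M$ of them. On the disjoint union $Z=Z_M=S\sqcup\cD$ we use the measure that gives mass $1/N$ to $s\in S$ and mass $\abs I/N$ to $I\in\cD$. Thus $S$ has measure $1$ and $\cD$ has measure $M$. We choose the rates
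\[
  \lambda_j=2^{-j}\quad(1\le j\le N+1),\qquad \mu_I=\lambda_{1+\max I},
\]
so that $\mu_I\le\lambda_s/2$ whenever $s\in I$. Define
\begin{equation}\label{eq:model}
  (A_Mf)(s)=\lambda_s\Bigl(f(s)-\eps\sum_{I\ni s}f(I)\Bigr),
  \qquad
  (A_Mf)(I)=\mu_If(I).
\end{equation}
Let $\delta_v$ be the indicator function of the point $v\in Z$. The functions $\delta_s$ and $\delta_I+\eps\sum_{s\in I}\lambda_s(\lambda_s-\mu_I)^{-1}\delta_s$ form a basis of eigenvectors, with eigenvalues $\lambda_s$ and $\mu_I$. For every function $F$ on $(0,\infty)$ we therefore have $(F(A_M)f)(I)=F(\mu_I)f(I)$ and
\begin{equation}\label{eq:calculus}
  (F(A_M)f)(s)=F(\lambda_s)f(s)
  +\eps\sum_{I\ni s}\frac{\lambda_s}{\lambda_s-\mu_I}
  \bigl(F(\mu_I)-F(\lambda_s)\bigr)f(I).
\end{equation}
The fraction lies in $[1,2]$. In particular, $e^{-tA_M}$ is positive.

\begin{lemma}[Bounds independent of the number of scales]\label{lem:upper}
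  Let $1<p<\infty$ and $c_p=2(1-2^{-1/p})^{-1}$. Then
  \[
    \norm{F(A_M)}_p\le\max_j\abs{F(\lambda_j)}
    +\eps c_p\sum_{j=1}^N\abs{F(\lambda_j)-F(\lambda_{j+1})}.
  \]
  Consequently, $\cN_\infty(A_M)\le1+\eps c_p$, and $\norm{e^{-zA_M}}_p\le1+\eps c_p\abs z/\operatorname{Re}z$ for $\operatorname{Re}z>0$.
\end{lemma}

\begin{proof}
  For $s\in I$, telescoping from $s$ to $\max I$ gives
  \[
    \abs{F(\mu_I)-F(\lambda_s)}\le\sum_{j\in I}\abs{F(\lambda_j)-F(\lambda_{j+1})}.
  \]
  The last term in \eqref{eq:calculus} is thus bounded in modulus by
  \[
    2\eps\sum_{j=1}^N\abs{F(\lambda_j)-F(\lambda_{j+1})}\,g_j(s),
    \qquad
    g_j(s)=\sum_{I\ni j}\abs{f(I)}\one_I(s).
  \]
  Fix $j$, let $I_0\subset\dots\subset I_{M-1}$ be the intervals containing $j$, and put $I_{-1}=\emptyset$. Set $a_m=(2^m/N)^{1/p}\abs{f(I_m)}$. On $I_k\setminus I_{k-1}$, which has measure at most $2^k/N$, the function $g_j$ equals $\sum_{m\ge k}\abs{f(I_m)}$. Young's convolution inequality yields
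  \[
    \norm{g_j}_{\Leb^p(S)}
    \le\Bigl(\sum_k\Bigl(\sum_{m\ge k}2^{-(m-k)/p}a_m\Bigr)^p\Bigr)^{1/p}
    \le\frac{c_p}2\Bigl(\sum_ma_m^p\Bigr)^{1/p}
    \le\frac{c_p}2\norm f_p.
  \]
  This proves the first estimate. On $(0,\infty)$, the functions $F_i(t\,\cdot)$ have supremum and total variation at most $1$, and $\lambda\mapsto e^{-z\lambda}$ has total variation $\abs z/\operatorname{Re}z$. The other two estimates follow.
\end{proof}

\begin{lemma}[Growth of the square function]\label{lem:lower}
  For $T\ge2^{N+2}$ we have $\cR_T(A_M)\ge\frac\eps6M^{1/2-1/p}$.
\end{lemma}

\begin{proof}
  We test \eqref{eq:square} with $f_I=\delta_I$ and $t_I=\mu_I^{-1}\le2^{N+1}$, for $I\in\cD$. The square function on the right is $\one_{\cD}$, whose norm is $M^{1/p}$. For $s\in I$, formula \eqref{eq:calculus} gives
  \[
    \bigl((1+t_IA_M)^{-1}\delta_I\bigr)(s)\ge\eps\Bigl(\frac12-\frac13\Bigr)=\frac\eps6.
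  \]
  The square function on the left is therefore at least $\eps M^{1/2}/6$ on $S$.
\end{proof}

\section{Schr\"odinger semigroups under singular limits}

From here until the last step of the proof of Theorem~\ref{thm:main}, we fix $d\ge2$ and $2<p<\infty$.

Let $O\subset\R^d$ be open and let $V:O\to[-c,\infty)$ be continuous, where $c\ge0$. We denote by $H(O,V)$ the self-adjoint operator associated with the closed form
\[
  \int_O\abs{\nabla u}^2+V\abs u^2\dd x,
  \qquad u\in\Sob_0^1(O),\quad\abs V^{1/2}u\in\Leb^2(O).
\]
Bounded functions of this operator are regarded as operators on $\Leb^2(\R^d)$ that vanish on $\Leb^2(\R^d\setminus O)$. Convergence of resolvents is understood in this sense. We use three standard facts.

\begin{enumerate}[label=(S\arabic*)]
  \item \emph{Domination} \cite[Chapter~4]{Ouhabaz}. If $O'\subset O$ is open and $f\ge0$, then
  \[
    0\le e^{-tH(O',V)}f\le e^{-tH(O,V)}f\le e^{ct}e^{t\Delta}f.
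  \]
  \item \emph{Analyticity} \cite[Chapter~III]{Stein}. A self-adjoint semigroup that is contractive on all Lebesgue spaces is analytic and contractive on $\Leb^q$, $1<q<\infty$, in a sector depending only on $q$. Applied to $H(O,V)+c$, this gives
  \[
    \norm{F_i(tH(O,V))}_q\le C_q(1+ct)e^{ct},\qquad t>0,
  \]
  where $C_q\ge1$ depends only on $q$. We put $C_*=2eC_p$.
  \item \emph{Monotone convergence} \cite{Simon}. If closed nonnegative forms increase, then their supremum, on the set where it is finite, is a closed form, and the resolvents decrease strongly to its resolvent. The limit form need not be densely defined.
\end{enumerate}
If the first resolvent in (S3) is compact, then the convergence holds in norm. This follows from Dini's theorem on the unit ball of $\Leb^2$ with its weak topology.

The point of the next lemma is that the constant $C_*$ does not depend on the lower bound of the potentials.

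\begin{lemma}[Stability of the semigroup bound]\label{lem:stability}
  Let $H_k=H(O_k,V_k)$ for $k\in\mathbb N\cup\{\infty\}$, where $V_k\ge-c$ with $c$ independent of $k$. If $H_k\to H_\infty$ in the norm-resolvent sense on $\Leb^2$, then, for every $T<\infty$,
  \[
    \limsup_{k\to\infty}\cN_T(H_k)\le\max\{C_*,\cN_T(H_\infty)\}.
  \]
\end{lemma}

\begin{proof}
  For $t\le(1+c)^{-1}$, fact (S2) gives $\norm{F_i(tH_k)}_p\le C_*$. For $(1+c)^{-1}\le t\le T$, we can write $F_i(tH_k)=g_{i,t}((H_k+c+1)^{-1})$, where the functions $g_{i,t}$ vanish at $0$ and form a compact subset of $\C([0,1])$. Hence $F_i(tH_k)\to F_i(tH_\infty)$ in norm on $\Leb^2$, uniformly for these $t$. By (S2) the operators are uniformly bounded on $\Leb^{2p}$. The Riesz--Thorin theorem gives uniform convergence in norm on $\Leb^p$.
\end{proof}

For large times we use a spectral gap. Let $H=H(O,V)$ with $O\subset B$ and $V\ge-c$, let $\Lambda>0$, and put $P=\one_{(-\infty,\Lambda)}(H)$. By (S1), $\norm{e^{-H}}_{\Leb^2\to\Leb^\infty}\le Ce^c$. Factoring out $e^{-H}$ and using $\Leb^\infty(B)\subset\Leb^p(B)\subset\Leb^2(B)$, we obtain
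\begin{equation}\label{eq:tail}
  \norm P_{\Leb^2\to\Leb^\infty}\le Ce^{c+\Lambda},
  \qquad
  \norm{F_i(tH)(1-P)}_p\le Ce^c\sup_{\lambda\ge\Lambda}e^\lambda F_i(t\lambda),
\end{equation}
with $C=C(d,p)$. The last expression tends to zero as $t\to\infty$.

We now introduce the single well. Let $\phi\in\C_c^\infty(\R^d)$ vanish outside $B$ and be a positive multiple of $\exp(-1/(1-\abs x^2))$ in $B$, with $\norm\phi_2=1$. In $B$ we set
\begin{equation}\label{eq:well}
  U=\frac{\Delta\phi}\phi
  =\frac{4\abs x^2}{(1-\abs x^2)^4}-\frac{8\abs x^2}{(1-\abs x^2)^3}-\frac{2d}{(1-\abs x^2)^2}.
\end{equation}
This function is bounded below, and $U\ge(1-\abs x^2)^{-4}$ near $\partial B$.

\begin{lemma}[The single well]\label{lem:well}
  The operator $H(B,U)$ is nonnegative, has compact resolvent, and its kernel is spanned by $\phi$. Moreover, $\cN_\infty(H(B,U))<\infty$.
\end{lemma}

\begin{proof}
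  Compactness follows from Rellich's theorem. The function $\phi$ lies in the form domain, and integration by parts shows that it is an eigenfunction with eigenvalue $0$. Since $B$ is connected, the lowest eigenvalue is simple and has a nonnegative eigenfunction. That eigenfunction is not orthogonal to $\phi$, so the lowest eigenvalue is $0$. Bounded times are controlled by (S2). For large times we use \eqref{eq:tail}, with $\Lambda$ equal to the second eigenvalue.
\end{proof}

\section{Wells, capacities, and the effective matrix}

Let $G$ be the Dirichlet Green function of $-\Delta$ in $B$. It is positive and continuous off the diagonal. Since $d\ge2$, we have $G(x,y)\to\infty$ as $y\to x$. We first choose the centres of the wells.

\begin{lemma}[Dyadic incidence from the Green function]\label{lem:points}
  For every $\eta>0$ there are distinct points $z_v\in B$, $v\in Z$, and numbers $b_I>0$, $I\in\cD$, such that
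  \[
    \abs{b_IG(z_s,z_I)-\one_I(s)}<\eta,\qquad s\in S,\quad I\in\cD.
  \]
\end{lemma}

\begin{proof}
  For $m=M-1,\dots,0$ in turn, we construct points $z_I$ and numbers $b_I$ for $\abs I\ge2^m$, and auxiliary points $\zeta_J$ for $\abs J=2^m$. All the points of one stage will be distinct, and $b_IG(\zeta_J,z_I)$ will differ by less than $\eta$ from $1$ if $J\subset I$ and from $0$ otherwise. For $m=M-1$ there is only one interval $I$. We take any $\zeta_I\ne z_I$ and put $b_I=G(\zeta_I,z_I)^{-1}$.

  To pass from $m$ to $m-1$, replace each $\zeta_J$ by two distinct points, one for each half of $J$. By continuity, the existing inequalities persist if the new points are close enough to $\zeta_J$. For each $I$ of length $2^{m-1}$, now choose $z_I\ne\zeta_I$ close to $\zeta_I$ and put $b_I=G(\zeta_I,z_I)^{-1}$. As $z_I\to\zeta_I$, we have $b_I\to0$, while $G(\zeta_J,z_I)$ stays bounded for the other intervals $J$ of this length. The new inequalities therefore hold when $z_I$ is close enough to $\zeta_I$. At the end we put $z_s=\zeta_{\{s\}}$ for $s\in S$.
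\end{proof}

Let $D_v$ be the open ball with centre $z_v$ and radius $r_v$. We assume that the closures are disjoint and contained in $B$, and set $O=B\setminus\bigcup_v\overline{D_v}$. Let $h_w\in\Sob_0^1(B)$ be harmonic in $O$ and equal to $\delta_{vw}$ on each $D_v$. The capacitance matrix is
\[
  C_{vw}=\int_B\nabla h_v\cdot\nabla h_w\dd x.
\]
Let $g_v\in\Sob_0^1(B)$ equal $1$ on $D_v$ and be harmonic in $B\setminus\overline{D_v}$. Its energy $\mathfrak c_v=\int_B\abs{\nabla g_v}^2\dd x$ is the capacity of $D_v$ in $B$. As $d\ge2$, it tends to zero with $r_v$.

\begin{lemma}[Capacitance of small wells]\label{lem:capacity}
  Keep the centres fixed and let $\max_vr_v\to0$. Then
  \[
    C_{vw}=-\mathfrak c_v\mathfrak c_w\bigl(G(z_v,z_w)+o(1)\bigr),\qquad v\ne w.
  \]
\end{lemma}

\begin{proof}
  In $B$ we have $-\Delta h_w=\sum_u\nu_{uw}$, where $\nu_{uw}$ is a measure on $\partial D_u$ given by the normal derivative. Each $\nu_{uw}$ has a fixed sign because $0\le h_w\le1$. Testing with $h_u$ shows that its total mass is $C_{uw}$. Likewise, $-\Delta g_v$ is a positive measure on $\partial D_v$ of mass $\mathfrak c_v$. The Green representation gives $g_v=\mathfrak c_v(G(z_u,z_v)+o(1))$ uniformly on $\partial D_u$ for $u\ne v$. Evaluating $\int_B\nabla g_v\cdot\nabla h_w\dd x$ in two ways, we obtain
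  \[
    \mathfrak c_w\delta_{vw}
    =C_{vw}+\mathfrak c_v\sum_{u\ne v}\bigl(G(z_u,z_v)+o(1)\bigr)C_{uw}.
  \]
  Since all capacities tend to zero, this first yields $\max_u\abs{C_{uw}}\le2\mathfrak c_w$ for small radii, and then $C_{uw}=\mathfrak c_w(\delta_{uw}+o(1))$. Inserting the latter into the sum proves the assertion.
\end{proof}

Put $\kappa=d/2-d/p>0$. In the next proposition, $\ell^p(Z)$ carries the counting measure.

\begin{proposition}[The effective matrix]\label{prop:effective}
  Fix the balls $D_v$ and numbers $\alpha_v>0$, $\gamma_v\in\R$. Suppose that the matrix
  \begin{equation}\label{eq:effective}
    \sfA_{vw}=\Bigl(\frac{r_w}{r_v}\Bigr)^\kappa\frac{C_{vw}}{\alpha_v\alpha_w}+\gamma_v\delta_{vw},
  \end{equation}
  acting on $\ell^p(Z)$, has its spectrum in the open right half-plane. Then there are real potentials $V_\sigma\in\C_c^\infty(B)$, $0<\sigma\le1$, such that $H_\sigma=H(B,V_\sigma)$ satisfies
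  \[
    \limsup_{\sigma\to0}\cN_\infty(H_\sigma)\le C_{**}\cN_\infty(\sfA),
    \qquad
    \liminf_{\sigma\to0}\cR_\infty(H_\sigma)\ge\cR_\infty(\sfA).
  \]
  The constant $C_{**}$ depends only on $d$ and $p$.
\end{proposition}

\begin{proof}
  Choose a real $\gamma\in\C_c^\infty(B)$ that equals $\gamma_v$ on $D_v$, and define
  \[
    \phi_v(x)=r_v^{-d/2}\phi\Bigl(\frac{x-z_v}{r_v}\Bigr),
    \qquad
    \Phi_\sigma=\sigma+\sum_v\alpha_v\phi_v,
    \qquad
    V_\sigma=\frac{\Delta\Phi_\sigma}{\Phi_\sigma}+\sigma^2\gamma.
  \]
  We also use the notation $\Phi_\sigma$ for $\sigma=0$. Integration by parts shows that the form $q_\sigma$ of $H_\sigma$ satisfies the ground-state identity
  \begin{equation}\label{eq:ground}
    q_\sigma(\Phi_\sigma\psi,\Phi_\sigma\psi')
    =\int_B\Phi_\sigma^2\bigl(\nabla\psi\cdot\nabla\psi'+\sigma^2\gamma\psi\psi'\bigr)\dd x
  \end{equation}
  for real $\psi,\psi'\in\Sob_0^1(B)$.

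  \smallskip
  \emph{Step 1: decoupling.}
  Let $U_0=\Delta\phi_v/\phi_v$ on $D_v$ and $U_0=0$ on $O$. Then, almost everywhere,
  \[
    V_\sigma=\frac{\Phi_0}{\Phi_0+\sigma}U_0+\sigma^2\gamma.
  \]
  These potentials are bounded below uniformly in $\sigma$. As $\sigma\downarrow0$, the positive part of the first term increases to $U_0^+$. Its negative part converges uniformly, because $U_0^-$ is bounded and supported in a compact subset of $\{\Phi_0>0\}$. By \eqref{eq:well}, a function $u\in\Sob_0^1(B)$ with $U_0^+\abs u^2\in\Leb^1$ has zero trace on every $\partial D_v$. Hence (S3) gives norm-resolvent convergence of $H_\sigma$ to
  \[
    H_0=H(O,0)\oplus\bigoplus_vH(D_v,U_0).
  \]
  Each $H(D_v,U_0)$ is a rescaled copy of $H(B,U)$, and $\cN_\infty$ is invariant under rescaling. By (S2) and Lemma~\ref{lem:stability}, for every $T<\infty$,
  \begin{equation}\label{eq:short}
    \limsup_{\sigma\to0}\cN_T(H_\sigma)\le\max\{C_*,\cN_\infty(H(B,U))\}.
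  \end{equation}
  By Lemma~\ref{lem:well}, the kernel $E$ of $H_0$ has the orthonormal basis $(\phi_v)$, and the rest of the spectrum lies in $[2\Lambda,\infty)$ for some $\Lambda>0$. The projections $P_\sigma=\one_{(-\infty,\Lambda)}(H_\sigma)$ converge in norm on $\Leb^2$ to the orthogonal projection $P_0$ onto $E$. In particular, they have rank $\dim E$ for small $\sigma$.

  \smallskip
  \emph{Step 2: the low-energy part.}
  Let $K_0$ be the self-adjoint operator that vanishes on $E^\perp$ and satisfies
  \[
    \langle K_0\phi_w,\phi_v\rangle=\frac{C_{vw}}{\alpha_v\alpha_w}+\gamma_v\delta_{vw}.
  \]
  We claim that $K_\sigma:=\sigma^{-2}H_\sigma P_\sigma\to K_0$ in norm on $\Leb^2$.

  The functions $\Phi_\sigma h_v=\alpha_v\phi_v+\sigma h_v$ converge in $\Leb^2$ to a basis of $E$. Since $\Phi_\sigma=\sigma$ wherever $\nabla h_v\ne0$, identity \eqref{eq:ground} gives $q_\sigma(\Phi_\sigma h_v,\Phi_\sigma h_w)=O(\sigma^2)$. It also gives $H_\sigma\ge-\sigma^2\norm\gamma_\infty$. By the min--max principle, the lowest $\dim E$ eigenvalues are $O(\sigma^2)$. Thus $K_\sigma$ remains bounded.

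  Fix $w$ and put $\psi_\sigma=P_\sigma\phi_w/\Phi_\sigma\in\Sob_0^1(B)$. From \eqref{eq:ground} and $\Phi_\sigma\ge\sigma$ we obtain
  \[
    \norm{\nabla\psi_\sigma}_2^2\le\langle K_\sigma\phi_w,\phi_w\rangle+\norm\gamma_\infty.
  \]
  Hence $\psi_\sigma$ is bounded in $\Sob_0^1(B)$. Every weak limit point $\psi$ satisfies $\Phi_0\psi=\phi_w$. It follows that $\psi-h_w/\alpha_w$ vanishes on all the wells, and so belongs to $\Sob_0^1(O)$. As $h_v$ is harmonic in $O$, we get $\int_B\nabla\psi\cdot\nabla h_v\dd x=C_{vw}/\alpha_w$. Another application of \eqref{eq:ground} gives
  \begin{align*}
    \langle K_\sigma\phi_w,\Phi_\sigma h_v\rangle
    &=\int_B\nabla\psi_\sigma\cdot\nabla h_v\dd x
      +\int_B\gamma\,(P_\sigma\phi_w)\,\Phi_\sigma h_v\dd x\\
    &\longrightarrow\frac{C_{vw}}{\alpha_w}+\alpha_v\gamma_v\delta_{vw}.
  \end{align*}
  Since $\Phi_\sigma h_v\to\alpha_v\phi_v$, this shows $P_0K_\sigma P_0\to K_0$. The claim follows from $K_\sigma=P_\sigma K_\sigma P_\sigma$ and $P_\sigma\to P_0$.

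  \smallskip
  \emph{Step 3: passage to $\Leb^p$.}
  The $\phi_v$ are nonnegative and have disjoint supports. Hence
  \[
    J\xi=\sum_v\xi_v\frac{\phi_v}{\norm{\phi_v}_p}
  \]
  is an isometry from $\ell^p(Z)$ onto $(E,\norm\cdot_p)$ that preserves the norms of square functions. Since $\norm{\phi_v}_p=r_v^{-\kappa}\norm\phi_p$, we have $K_0J=J\sfA$. In particular, $K_0$ is positive definite on $E$. Moreover, $\norm{P_0}_p=\norm\phi_p\norm\phi_{p'}$, whatever the radii are.

  The operators $K_\sigma+1-P_\sigma$ on $\Leb^2(B)$ converge in norm to a positive definite operator. Therefore
  \begin{equation}\label{eq:slow}
    F_i(\tau\sigma^{-2}H_\sigma)P_\sigma\longrightarrow JF_i(\tau\sfA)J^{-1}P_0
  \end{equation}
  in norm on $\Leb^2$, uniformly in $\tau>0$. By \eqref{eq:tail}, both sides are uniformly bounded from $\Leb^2$ to $\Leb^\infty$ for small $\sigma$. By H\"older's inequality, \eqref{eq:slow} also holds in norm on $\Leb^p(B)$, uniformly in $\tau$.

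  Using \eqref{eq:tail} once more, choose $T$ independent of $\sigma$ such that $\norm{F_i(tH_\sigma)(1-P_\sigma)}_p\le1$ for $t\ge T$. Then
  \[
    \limsup_{\sigma\to0}\,\sup_{t\ge T}\norm{F_i(tH_\sigma)}_p
    \le1+\norm\phi_p\norm\phi_{p'}\cN_\infty(\sfA).
  \]
  Together with \eqref{eq:short} and $\cN_\infty(\sfA)\ge1$, this proves the first assertion.

  Finally, \eqref{eq:tail} and \eqref{eq:slow} give $e^{-\tau\sigma^{-2}H_\sigma}J\xi\to Je^{-\tau\sfA}\xi$ in $\Leb^p$ for every $\tau>0$. The semigroups are uniformly bounded for small $\sigma$. Taking Laplace transforms, we obtain
  \[
    (1+t\sigma^{-2}H_\sigma)^{-1}J\xi\longrightarrow J(1+t\sfA)^{-1}\xi,\qquad t>0.
  \]
  Applying this to each finite family in \eqref{eq:square} proves the second assertion.
\end{proof}

\section{The blocks and the potential}

We now tune the wells so that \eqref{eq:effective} approximates the matrix model.

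\begin{proposition}[One block]\label{prop:block}
  There is $C_0=C_0(d,p)\ge C_*$ with the following property. For every $M\ge1$ there are a real $V^{(M)}\in\C_c^\infty(B)$ and $T_M<\infty$ such that
  \[
    \cN_\infty\bigl(H(B,V^{(M)})\bigr)\le C_0,
    \qquad
    \cR_{T_M}\bigl(H(B,V^{(M)})\bigr)\ge\tfrac17M^{1/2-1/p}.
  \]
\end{proposition}

\begin{proof}
  Take $\eps=1$ in \eqref{eq:model}. Multiplication by the $p$-th roots of the masses identifies $\Leb^p(Z)$ with $\ell^p(Z)$. It turns $A_M$ into a matrix $\sfA^0$ whose only nonzero entries are
  \[
    \sfA^0_{ss}=\lambda_s,\qquad
    \sfA^0_{II}=\mu_I,\qquad
    \sfA^0_{sI}=-\lambda_s\abs I^{-1/p}\quad(s\in I).
  \]
  Matrices near $\sfA^0$ have their spectrum in the open right half-plane, and their semigroups decay at a uniform exponential rate. Hence $\cN_\infty$ is continuous at $\sfA^0$. The quantity $\cR_\infty$ is lower semicontinuous there, being a supremum of continuous functions. By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, all $\sfA$ in a neighbourhood of $\sfA^0$ satisfy
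  \begin{equation}\label{eq:neighbourhood}
    \cN_\infty(\sfA)<2+c_p,\qquad\cR_\infty(\sfA)>\tfrac17M^{1/2-1/p}.
  \end{equation}

  Given $\eta>0$, take $z_v$ and $b_I$ from Lemma~\ref{lem:points}. For small $\rho>0$, set
  \[
    r_I=\rho,\qquad r_s=\rho^{1+2/\kappa},\qquad
    k_I=b_I\abs I^{-1/p},\qquad k_s=\lambda_s,\qquad
    \alpha_v=\frac{\mathfrak c_v}{\rho k_v}.
  \]
  Choose $\gamma_v$ so that the matrix $\sfA$ in \eqref{eq:effective} has the same diagonal as $\sfA^0$. For $v\ne w$, Lemma~\ref{lem:capacity} gives
  \[
    \sfA_{vw}=-\rho^2\Bigl(\frac{r_w}{r_v}\Bigr)^\kappa k_vk_w\bigl(G(z_v,z_w)+o(1)\bigr)
    \qquad(\rho\to0).
  \]
  The factor $\rho^2(r_w/r_v)^\kappa$ equals $1$ if $v\in S$ and $w\in\cD$, and is at most $\rho^2$ otherwise. Thus
  \[
    \sfA_{sI}\longrightarrow-\lambda_s\abs I^{-1/p}b_IG(z_s,z_I),
  \]
  and all other off-diagonal entries tend to zero. Choosing first $\eta$ and then $\rho$ sufficiently small, we arrange that $\sfA$ lies in the above neighbourhood.

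  Let $V^{(M)}$ be the potential $V_\sigma$ of Proposition~\ref{prop:effective}, with $\sigma$ small. By \eqref{eq:neighbourhood}, the first assertion holds with $C_0=\max\{C_*,C_{**}(2+c_p)\}$, and $\cR_\infty(H(B,V^{(M)}))>\frac17M^{1/2-1/p}$. This strict inequality is witnessed by finitely many times, and we take $T_M$ larger than all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  \emph{Step 1: the potential.}
  Choose open balls $B_n$, $n\ge1$, with disjoint closures contained in $\Omega$, such that each compact subset of $\Omega$ meets only finitely many of these closures. Let $x_n$ be the centre of $B_n$. Let $B_n'$ be a strictly smaller concentric ball whose radius $\rho_n$ satisfies $\rho_n^2T_n\le1/n$, and put
  \[
    W_n(x)=\rho_n^{-2}V^{(n)}\Bigl(\frac{x-x_n}{\rho_n}\Bigr).
  \]
  Parabolic rescaling of Proposition~\ref{prop:block} gives
  \begin{equation}\label{eq:rescaled}
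    \cN_\infty(H(B_n',W_n))\le C_0,
    \qquad
    \cR_{1/n}(H(B_n',W_n))\ge\tfrac17n^{1/2-1/p}.
  \end{equation}
  Choose $0\le W_0\in\C^\infty(\Omega)$ that vanishes on every $B_n'$ and equals $\abs x^2$ outside $\bigcup_nB_n$. Choose also $0\le\chi_n\in\C_c^\infty(\Omega)$ with $\{\chi_n>0\}=B_n\setminus\overline{B_n'}$. For constants $L_n>0$ to be determined, we define
  \[
    V=W_0+\sum_{n\ge1}(W_n+L_n\chi_n).
  \]
  The sum is locally finite, so $V\in\C^\infty(\Omega)$.

  \smallskip
  \emph{Step 2: the heights of the walls.}
  For $n\ge0$, put
  \[
    \Omega_n=\Omega\setminus\bigcup_{m>n}\overline{B_m},
    \qquad H^{(n)}=H(\Omega_n,V).
  \]
  On the open set $\Omega_n$, the potential depends only on $L_1,\dots,L_n$ and differs from $\abs x^2$ by a bounded function. Hence $H^{(n)}$ has compact resolvent, and $\C_c^\infty(\Omega_n)$ is a core for its form. We choose the $L_n$ inductively so that
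  \begin{equation}\label{eq:induction}
    \cN_1(H^{(n)})<C_0+1.
  \end{equation}
  For $n=0$ this follows from (S2) with $c=0$. Suppose that it holds for $n-1$, and let $L_n\to\infty$. The forms of $H^{(n)}$ increase, and the limit is finite precisely on those elements of the form domain that vanish on the shell $B_n\setminus\overline{B_n'}$. By (S3),
  \[
    H^{(n)}\longrightarrow H^{(n-1)}\oplus H(B_n',W_n)
  \]
  in the norm-resolvent sense. Lemma~\ref{lem:stability} and \eqref{eq:rescaled} yield
  \[
    \limsup_{L_n\to\infty}\cN_1(H^{(n)})\le\max\{C_0,\cN_1(H^{(n-1)})\}<C_0+1.
  \]
  Thus \eqref{eq:induction} holds for a sufficiently large $L_n$, which we now fix.

  \smallskip
  \emph{Step 3: the semigroup.}
  By self-adjointness and interpolation, \eqref{eq:induction} gives $\|e^{-H^{(n)}}\|_2\le C_0+1$. Hence $H^{(n)}\ge-\omega$ with $\omega=\log(C_0+1)$. Every function in $\C_c^\infty(\Omega)$ is supported in some $\Omega_n$, so $-\Delta+V\ge-\omega$ on $\C_c^\infty(\Omega)$. Let $H$ be the Friedrichs extension, and equip its form domain with the inner product given by the form of $H+\omega+1$.

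  The form domains of the $H^{(n)}$ are increasing closed subspaces with dense union. For $f\in\Leb^2(\Omega)$, the function $(H^{(n)}+\omega+1)^{-1}f$ is the orthogonal projection of $(H+\omega+1)^{-1}f$ onto the $n$-th subspace. The resolvents therefore converge strongly, and so $F_i(tH^{(n)})\to F_i(tH)$ strongly on $\Leb^2$. By Fatou's lemma and (S1),
  \begin{equation}\label{eq:limit}
    \cN_1(H)\le C_0+1,
    \qquad
    e^{-tH}f\ge e^{-tH(B_n',W_n)}f\ge0\quad(f\ge0,\ n\ge1).
  \end{equation}

  Thus $e^{-tH}$ extends to a positive semigroup on $\Leb^p$ with $\norm{e^{-tH}}_p\le(C_0+1)e^{\omega t}$. Testing on $\Leb^2\cap\Leb^p$ and $\Leb^2\cap\Leb^{p'}$ shows that it is weakly continuous, and hence strongly continuous. Denote its generator by $-H_p$. If $u\in D(H)$ and $u,Hu\in\Leb^p$, then the identity
  \[
    u-e^{-tH}u=\int_0^te^{-\tau H}Hu\dd\tau
  \]
  shows that $u\in D(H_p)$ and $H_pu=Hu$. This applies to $u\in\C_c^\infty(\Omega)$ and to $u=e^{-tH}f$ with $f\in\Leb^2\cap\Leb^p$. Since $H_p$ is closed, $\cN_1(H_p)\le C_0+1$, and the semigroup is analytic. By duality, all of this also holds on $\Leb^{p'}$, and $H_p$ and $H_{p'}$ are adjoint to each other. As both domains contain $\C_c^\infty(\Omega)$, both operators act as $-\Delta+V$ in distributions.

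  \smallskip
  \emph{Step 4: failure of maximal regularity.}
  Let $0<T<1/\omega$. Taking Laplace transforms in \eqref{eq:limit}, we obtain
  \[
    \abs{(1+tH(B_n',W_n))^{-1}f}\le(1+tH_p)^{-1}\abs f,\qquad0<t<T.
  \]
  By \eqref{eq:rescaled}, $\cR_T(H_p)\ge\frac17n^{1/2-1/p}$ for every $n\ge1/T$. Hence $\cR_T(H_p)=\infty$. The duality between $\Leb^p(\ell^2)$ and $\Leb^{p'}(\ell^2)$ gives $\cR_T(H_{p'})=\infty$ on $\Leb^{p'}$. By Proposition~\ref{prop:criterion}, neither operator has maximal regularity. This covers the exponents below $2$ as well.

  Finally, we replace $V$ by $V+\omega+1$. This gives the lower bound $1$ and makes the semigroup exponentially stable and bounded analytic, without affecting maximal regularity.
\end{proof}

\begin{remark}[The role of the dimension]
  We used $d\ge2$ in Lemmas~\ref{lem:points} and~\ref{lem:capacity}, through the singularity of the Green function. The argument does not decide whether a real Schr\"odinger operator on the line can be a counterexample.
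\end{remark}

\section{Consequences for positive semigroups and ergodic averages}

We return to the matrices of Section~\ref{sec:model}, with arbitrary $1<p<\infty$ and $0<\eps\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
  Let $A_M^*$ be the adjoint of $A_M$ with respect to the measure on $Z_M$, and put $\theta_M=M2^{N+2}$, where $N=2^{M-1}$. On the disjoint union of two copies of each $Z_M$, consider the semigroup
  \[
    e^{-zA}=\bigoplus_{M\ge1}\bigl(e^{-z\theta_MA_M}\oplus e^{-z\theta_MA_M^*}\bigr),
    \qquad\operatorname{Re}z>0.
  \]
  It does not depend on $p$ and is positive for real $z$. Lemma~\ref{lem:upper} and duality give
  \[
    \norm{e^{-zA}}_p\le1+\eps\max\{c_p,c_{p'}\}\frac{\abs z}{\operatorname{Re}z}.
  \]
  Strong continuity and analyticity hold on finitely supported functions, and extend to $\Leb^p$ by density. We apply Lemma~\ref{lem:lower} to $A_M$ if $p>2$, and its dual to $A_M^*$ if $p<2$. In both cases,
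  \[
    \cR_{1/M}(A)\ge\frac\eps6M^{\abs{1/2-1/p}}\qquad(M\ge1).
  \]
  Proposition~\ref{prop:criterion} excludes maximal regularity for $p\ne2$. For $p=2$ it holds by de Simon's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
  Let $s\in S$ and $2^s<k\le2^{s+1}$. Then $1<k\lambda_s\le2$, and \eqref{eq:calculus} gives
  \[
    (e^{-kA_M}\one_{\cD})(s)\ge\eps M\bigl(e^{-k\lambda_s/2}-e^{-k\lambda_s}\bigr)\ge\frac{\eps M}5.
  \]
  Taking $n=2^{s+1}$, we deduce that
  \begin{equation}\label{eq:maximal}
    \sup_n\frac1n\sum_{k=1}^ne^{-kA_M}\one_{\cD}\ge\frac{\eps M}{10}\quad\text{on }S,
    \qquad\text{whereas}\qquad\norm{\one_{\cD}}_p=M^{1/p}.
  \end{equation}

  Put $M_j=2^{j^2}$ and let $Q_0=\bigoplus_je^{-A_{M_j}}$ act on $Y=\Leb^p(\bigsqcup_{j\ge1}Z_{M_j})$. For a function $g$ on $Z_M$, let $E_Mg$ be the step function on $(0,1]$ with value $g(s)$ on $((s-1)/N,s/N]$. The map $E_M$ is a positive contraction. Hence
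  \[
    E(g_j)_{j\ge1}=\eps\sum_{j\ge1}2^{-j}E_{M_j}g_j
  \]
  defines a positive operator from $Y$ to $\Leb^p(0,1)$ of norm at most $\eps$. On the Lebesgue space $\Leb^p(0,1)\oplus_pY$, set $Q(h,g)=(EQ_0g,Q_0g)$. Then $Q$ is positive, and $Q^n(h,g)=(EQ_0^ng,Q_0^ng)$ for $n\ge1$. By Lemma~\ref{lem:upper},
  \[
    \norm{Q^n}_p\le(1+\eps)(1+\eps c_p)\le1+\delta
  \]
  if $\eps$ is small.

  Let $g\in Y$ have the components $g_j=2^{-j}M_j^{-1/p}\one_{\cD}$ on $Z_{M_j}$, and put $f=(0,g)$. By positivity and \eqref{eq:maximal}, almost everywhere on $(0,1)$ and for every $j$,
  \[
    \sup_n\frac1n\sum_{k=1}^nQ^kf\ge\frac{\eps^2}{10}4^{-j}M_j^{1-1/p}.
  \]
  The right-hand side tends to infinity with $j$.
\end{proof}

\section{Comparison with sufficient hypotheses in the literature}

We close by recording which of the usual routes to maximal regularity are unavailable for our Schr\"odinger operator, although it is self-adjoint on $\Leb^2$ and its semigroup is positive.

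\begin{corollary}[Failure of the standard criteria]
  Let $H_p$ be the operator constructed in Theorem~\ref{thm:main}, and let $\omega\ge0$. Then
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item the estimate $\norm{e^{-tH_p}}_p\le e^{\omega t}$ fails for some $t>0$;
    \item there are no $C,b>0$ such that $e^{-tH_p}f\le Ce^{\omega t}e^{bt\Delta}f$ for all $t>0$ and $f\ge0$;
    \item $\omega+H_p$ is not $R$-sectorial of any angle, and has no bounded $\Sob^\infty$-calculus on any sector.
  \end{enumerate}
\end{corollary}

\begin{proof}
  If the estimate in (i) held for all $t$, then $-(\omega+H_p)$ would generate an analytic semigroup of positive contractions. Weis' theorem \cite{Weis2} would give maximal regularity, contrary to Theorem~\ref{thm:main}.

  The proof of that theorem shows that $\cR_T(H_p)=\infty$ for every small $T$. This property is unchanged by adding a constant $a\ge0$ to the operator, since
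  \[
    (1+t(a+A))^{-1}=\frac1{1+ta}\Bigl(1+\frac t{1+ta}A\Bigr)^{-1}.
  \]
  A bound as in (ii) would imply $(1+tH_p)^{-1}f\le2C(1-2bt\Delta)^{-1}f$ for $f\ge0$ and $\omega t\le1/2$. The Laplacian has maximal regularity on $\Leb^p(\R^d)$, so Proposition~\ref{prop:criterion} would give $\cR_T(H_p)<\infty$ for small $T$, a contradiction.

  Finally, $R$-sectoriality of $\omega+H_p$ of any angle includes the estimate $\cR_\infty(\omega+H_p)<\infty$, which fails. A bounded $\Sob^\infty$-calculus gives bounded imaginary powers of angle less than $\pi$, and on $\Leb^p$ these imply $R$-sectoriality \cite{CP}. This proves (iii).
\end{proof}

\end{document}
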